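\documentclass[conference,onecolumn]{IEEEtran}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\E}{\mathbf{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Poi}{\mathsf{Poi}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\diag}{diag}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remarks*}{Remarks}

\begin{document}

\title{The Price of Tolerance in Quantum State Testing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, up to universal constants, how many copies of two unknown $d$-dimensional quantum states are needed to decide whether their trace distance is at most $\eta$ or at least $\eta+\eps$. The answer does not change if one of the states is known to be maximally mixed. It was previously known only for very small and for large tolerance $\eta$, with a gap polynomial in $d$ in between. For a small constant $\eps$, it is $d+d^2\eta^2/\log^4(e+d\eta^2)$. We follow the approach of Ohannessian, Tan and Dahleh to large alphabet estimation. We first write the trace distance as an integral against a classical `shadow' of the two states. We then construct an operator-valued pseudo-empirical measure for a Poisson mixture of this shadow, and build the test from it. The matching lower bound changes the spectrum one eigenvalue at a time.
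\end{abstract}

\section{Introduction}

We determine the number of copies required for tolerant testing of quantum states in trace distance. No device prepares its target state exactly, so a useful test must accept states that are merely close to the target. This leads to the following problem.

\begin{definition} \label{def:problem}
Let $\rho$ and $\sigma$ be density matrices on $\CC^d$, and let $T(\rho,\sigma)=\frac12\|\rho-\sigma\|_1$. An \emph{$(\eta,\eps)$-test} with $N$ copies is a measurement on $\rho^{\otimes N}\otimes\sigma^{\otimes N}$ that satisfies both of the following.
\begin{itemize}
\item[(i)] If $T(\rho,\sigma)\le\eta$, it accepts with probability at least $2/3$.
\item[(ii)] If $T(\rho,\sigma)\ge\eta+\eps$, it rejects with probability at least $2/3$.
\end{itemize}
We speak of \emph{closeness testing} when both states are unknown, of \emph{certification} when $\sigma$ is known, and of \emph{mixedness testing} when $\sigma=I/d$. The \emph{copy complexity} is the least possible $N$, taken for the worst $\sigma$ in the case of certification.
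\end{definition}

Each of these three problems is at least as hard as the next. They are understood at the two ends of the range of $\eta$:
\begin{itemize}
\item For $\eta=0$, the copy complexity is $\Theta(d/\eps^2)$. The lower bound is due to O'Donnell and Wright \cite{OW15}, and the closeness test to B\u{a}descu, O'Donnell and Wright \cite{BOW}. That test estimates the Hilbert--Schmidt distance, so it also tolerates $\eta$ of order $\eps/\sqrt d$.
\item For $\eta$ of order $\eps$ or more, the problem amounts to estimating $T$ to within $\eps$. This takes $\Theta(d^2\min\{(\eps\log d)^{-2},(\eps\log d)^{-4}\})$ copies, by the recent lower bound of Wang \cite{Wang} and the estimator of Chen, Gao and Wang \cite{CGW}.
\end{itemize}
For $\eps/\sqrt d\ll\eta\ll\eps$, the only bounds we are aware of are those inherited from the two ends. With $\eps$ constant and $\eta=d^{-1/4}$, for example, they place the answer between $d$ and $d^2/\log^4d$. For classical distributions, Canonne, Jain, Kamath and Li \cite{CJKL} found the corresponding trade-off up to a logarithmic factor, and named it the price of tolerance. We find the quantum price up to constants. For $0\le\theta\le\eps$, let
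\begin{equation} \label{eq:R}
u=\frac{\theta}{\eps^2},\qquad L=\log\Big(e+\frac{d\theta^2}{\eps^2}\Big),\qquad
R(d,\theta,\eps)=d\,\min\Big\{\frac uL,\ \frac{u+u^2}{L^2}\Big\}.
\end{equation}

\begin{theorem} \label{thm:main}
Let $d\ge2$, $0\le\eta\le1/3$ and $0<\eps\le10^{-3}$. The copy complexities of closeness testing, certification and mixedness testing are all within universal constant factors of
\begin{equation} \label{eq:main}
N^*(d,\eta,\eps)=\frac d{\eps^2}+R\big(d,\min\{\eta,\eps\},\eps\big)^2 .
\end{equation}
The upper bound holds for all $\eta\ge0$ and $0<\eps\le1$.
\end{theorem}

In the example above, the answer is $d^{3/2}/\log^4d$. At the two ends, (\ref{eq:main}) agrees with the known results. Our contribution is the whole range in between, for both the upper and the lower bound.

Our method comes from Ohannessian, Tan and Dahleh \cite{OTD}, whom we call OTD. They work in the rare-events regime of \cite{WVK}, where the sample is too small for the empirical distribution to converge. They write each estimand as an integral against a `shadow' distribution. They then observe that the Good-Turing estimator \cite{Good} behaves like an empirical measure drawn from a Poisson mixture of the shadow, although no such sample exists. We show that both steps have counterparts for two states that do not commute.

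In Section \ref{sec:shadow}, we obtain the shadow from a theorem of Hein\"avaara \cite{Hein}. In Section \ref{sec:method}, we reduce testing to the accurate estimation of a surrogate for $T$, and show how to set aside the few large eigenvalues. In Section \ref{sec:pseudo}, we construct the pseudo-empirical measure. Its entries are observables, and it lets $n$ copies play the part of somewhat more than $\sqrt n$ classical samples. In Section \ref{sec:surrogates}, we build two surrogates, one for each branch of the minimum in (\ref{eq:R}). Section \ref{sec:lower} contains the lower bound. In Section \ref{sec:applications}, we complete the proof of Theorem \ref{thm:main} and extend it to states of low rank. We credit the other techniques that we borrow where we use them.

\subsubsection*{Notation}
We write $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_2$ for the operator, trace and Hilbert--Schmidt norms. The letters $C$ and $c$ denote positive universal constants that may change from line to line. The parameter $K$ is always a positive integer, so $e^{CK}$ absorbs constant factors and powers of $K$.

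\section{The Shadow of a Pair of States} \label{sec:shadow}

\subsection{Definitions}

By a \emph{pair} we mean two positive semidefinite $d\times d$ matrices $(A,B)$, each of trace at most $1$. We keep the notation $T(A,B)=\frac12\|A-B\|_1$, and note that $T(A,B)\le1$. A pair has in general no joint eigenvalues. The main theorem of \cite{Hein} provides a substitute, the tracial joint spectral measure.

\begin{theorem}[Hein\"avaara] \label{thm:hein}
For any Hermitian $d\times d$ matrices $A$ and $B$, there is a positive measure $\mu$ on $\RR^2\setminus\{0\}$ with the following property. For every measurable $f$ such that $f(t)/t$ is locally integrable, and all $x,y\in\RR$,
\begin{equation} \label{eq:hein}
\int f(xa+yb)\ud\mu(a,b)=\int_0^1\frac{1-t}t\,\tr f\big(t(xA+yB)\big)\ud t .
\end{equation}
\end{theorem}

For a pair, taking $f$ to be the distance to $[0,1]$ shows that $\mu$ is carried by $[0,1]^2$. Taking $f(t)=t$ gives $\int(a+b)\ud\mu=\frac12\tr(A+B)$. The total mass of $\mu$ is typically infinite.

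\begin{definition}
The \emph{shadow} of a pair is the measure $\mathrm{d}P=(a+b)\ud\mu$. For two states, it is a probability measure.
\end{definition}

\subsection{Examples}

Suppose that two states commute, with eigenvalues $p_i$ and $q_i$. Then $P$ is the law of $U\cdot(p_X,q_X)$, where $X\sim(p+q)/2$ and $U$ is independent with density $2(1-t)$ on $[0,1]$. Apart from scaling and the factor $U$, this is the two-sequence version of the shadow used by OTD. For general states, Schmitt \cite{Schmitt} has used $\mu$ to represent the relative entropy.

We need the following integrals. The choices $f(t)=|t|$ and $f(t)=|t|^{1/2}$, with the Cauchy--Schwarz inequality applied to the eigenvalues, give
\begin{equation} \label{eq:integrals}
\int|a-b|\ud\mu=T(A,B),\qquad
\int\sqrt{|a-b|}\ud\mu\le\tfrac43\sqrt{2d\,T(A,B)},\qquad
\int\sqrt{a+b}\ud\mu\le\tfrac43\sqrt{2d}.
\end{equation}
In particular $T=\int\frac{|a-b|}{a+b}\ud P$, which is the form of a canonical estimand in OTD. The choice $f(t)=e^t-1$ gives
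\begin{equation} \label{eq:laplace}
\int\big(e^{za+wb}-1\big)\ud\mu=\int_0^1\frac{1-t}t\Big(\tr e^{t(zA+wB)}-d\Big)\ud t .
\end{equation}
Both sides are entire in $(z,w)$, so this holds for all $z,w\in\CC$.

\section{Testing Methodology} \label{sec:method}

In the intermediate range of $\eta$, there are too few copies to estimate $T$, even within a constant factor. We estimate instead a smoother quantity, which never exceeds $T$ and is at least quadratic in $T$.

\begin{definition}
A real function $\Psi$ of pairs is a \emph{surrogate of resolution $\delta>0$} if, for every pair, with $T=T(A,B)$,
\begin{equation*}
\frac{T^2}{T+\delta}\le\Psi(A,B)\le T .
\end{equation*}
\end{definition}

The resolution may be much larger than $1$. The first lemma says what resolution and what accuracy a test requires.

\begin{lemma} \label{lem:threshold}
Let $\theta>0$ satisfy $\min\{\eta,\eps\}\le\theta\le\eps$, and let $0<\delta\le\eps^2/(4\theta)$. Suppose that
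\begin{equation*}
\frac{T^2}{T+\delta}-\frac\theta5\le Y\le T+\frac\theta5 .
\end{equation*}
Then $Y<\eta+\theta/4$ if $T\le\eta$, and $Y>\eta+\theta/4$ if $T\ge\eta+\eps$.
\end{lemma}
\begin{IEEEproof}
The first claim is immediate. For the second, it suffices to show that $T^2/(T+\delta)\ge\eta+\theta/2$, or equivalently that $T(T-\eta-\theta/2)\ge(\eta+\theta/2)\delta$. The left side is at least $T\eps/2$. If $\theta=\eps$, the right side is at most $T\eps/4$. Otherwise $\eta\le\theta$, and the right side is at most $3\eps^2/8\le T\eps/2$.
\end{IEEEproof}

Our variance bounds deteriorate when the states have large eigenvalues. We call a pair \emph{$K$-flat} if $\|A+B\|\le2/K$. Every pair is $1$-flat. We obtain flatter pairs by projecting away a few directions, as is done for spectrum estimation in \cite{PTTW,PSTW,BST}.

\begin{lemma} \label{lem:flat}
From $1600\,dK^2$ copies of $\rho$ and $\sigma$, one can find a projector $Q$ such that, with probability at least $0.99$, the pair $(A,B)=(Q\rho Q,Q\sigma Q)$ has the following properties.
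\begin{itemize}
\item[(i)] It is $K$-flat, and $T(A,B)\le T(\rho,\sigma)$.
\item[(ii)] For every continuous $f:\RR\to\RR$ of total variation $V$, we have $|\tr f(\rho-\sigma)-\tr f(A-B)|\le4KV$.
\end{itemize}
\end{lemma}
\begin{IEEEproof}
Given $N$ copies of a state $\omega$, the tomography procedure of \cite{OW16} returns a state $\tilde\omega$ with $\E\|\tilde\omega-\omega\|_2^2\le4d/N$. Apply it to $\omega=(\rho+\sigma)/2$. By Markov's inequality, $\|\tilde\omega-\omega\|\le1/(2K)$ with probability at least $0.99$. Let $Q$ project on the eigenvectors of $\tilde\omega$ with eigenvalue at most $1/(2K)$. Then $\|Q\omega Q\|\le1/K$. Compression does not increase the trace norm, so (i) follows.

The rank of $I-Q$ is at most $2K$, so $\rho-\sigma$ and $A-B$ differ by a matrix of rank at most $4K$. By Weyl's inequalities, their eigenvalue counting functions differ by at most $4K$ at every point. Integration by parts gives (ii).
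\end{IEEEproof}

It remains to find surrogates of fine resolution that can be estimated very accurately on flat pairs.

\section{A Quantum Pseudo-Empirical Measure} \label{sec:pseudo}

\subsection{Definitions and Properties}

It is convenient to use a Poisson number of copies. For a positive semidefinite matrix $\tau$ on a finite-dimensional space $\mathcal H$, define the state
\begin{equation*}
\Poi(\tau)=e^{-\tr\tau}\bigoplus_{N\ge0}\frac{\tau^{\otimes N}}{N!}\qquad\text{on }\bigoplus_{N\ge0}\mathcal H^{\otimes N}.
\end{equation*}
It consists of a $\mathrm{Poisson}(\tr\tau)$ number of copies of $\tau/\tr\tau$. Two properties follow from the binomial expansion.
\begin{itemize}
\item \emph{Thinning.} Measuring $\{Q,I-Q\}$ on each copy, and keeping the copies with outcome $Q$, turns $\Poi(\tau)$ into $\Poi(Q\tau Q)$.
\item \emph{Superposition.} Shuffling the copies of $\Poi(\tau)\otimes\Poi(\tau')$ uniformly at random yields $\Poi(\tau+\tau')$.
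\end{itemize}
We represent a pair by $\tau=A\oplus B$ on $\mathcal H=\CC^2\otimes\CC^d$. A copy of $\frac12(\rho\oplus\sigma)$ costs one copy of $\rho$ or of $\sigma$. Thus, for any known projector $Q$, we can prepare $\Poi\big(n(Q\rho Q\oplus Q\sigma Q)\big)$ from $2n$ copies on average.

\begin{definition}
A function $F$ of matrices on $\mathcal H$ is \emph{admissible} if $F(\tau)=\sum_{k\ge0}\frac1{k!}\tr(F_k\tau^{\otimes k})$, where the operator $F_k$ commutes with permutations of the $k$ factors, and $\|F_k\|$ grows at most exponentially in $k$. Its \emph{estimator} at intensity $n>0$ is the operator
\begin{equation*}
\hat F=\bigoplus_{N\ge0}\ \sum_{S\subseteq\{1,\dots,N\}}n^{-|S|}F_S ,
\end{equation*}
where $F_S$ is $F_{|S|}$ acting on the copies in $S$.
\end{definition}

By polarization, $F$ determines the $F_k$. If $F$ is real on Hermitian matrices, then each $F_k$ is Hermitian, and $\hat F$ is an observable. Let $D_j=D_jF(\tau)$ be the permutation-invariant operators defined by $F(\tau+H)=\sum_j\frac1{j!}\tr(D_jH^{\otimes j})$, and put
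\begin{equation} \label{eq:sd}
\sd(F)^2=\sum_{j\ge1}\frac{\tr(\tau^{\otimes j}D_j^*D_j)}{j!\,n^j}.
\end{equation}
Let $\sd_2(F)^2$ be the same sum over $j\ge2$. For fixed $\tau$ and $n$, both $\sd$ and $\sd_2$ are seminorms in $F$. The next lemma is a Poisson form of the Efron--Stein expansion that Bakshi, Singh and Tan \cite{BST} use for polynomials of a single state.

\begin{lemma} \label{lem:variance}
Let $F$ be admissible and real on Hermitian matrices. The outcome of measuring $\hat F$ on $\Poi(n\tau)$ has mean $F(\tau)$ and standard deviation $\sd(F)$.
\end{lemma}
\begin{IEEEproof}
The mean is $e^{-n\tr\tau}\sum_{N\ge k\ge0}\frac{n^{N-k}}{N!}\binom Nk(\tr\tau)^{N-k}\tr(F_k\tau^{\otimes k})=F(\tau)$.

Let $G_{j,a}$ be the partial trace of $F_{j+a}(I\otimes\tau^{\otimes a})$ over the last $a$ factors, so that $D_j=\sum_aG_{j,a}/a!$. Consider sets $S,S'$ with $|S\cap S'|=j$, $|S\setminus S'|=a$ and $|S'\setminus S|=b$, and let $i=N-j-a-b$. There are $N!/(j!\,a!\,b!\,i!)$ choices of such sets, and each gives
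\begin{equation*}
\tr(\tau^{\otimes N}F_SF_{S'})=(\tr\tau)^i\,\tr(\tau^{\otimes j}G_{j,a}G_{j,b}).
\end{equation*}
Multiply by $e^{-n\tr\tau}n^{N-2j-a-b}/N!$ and sum over $i$. The second moment becomes
\begin{equation*}
\sum_{j,a,b\ge0}\frac{\tr(\tau^{\otimes j}G_{j,a}G_{j,b})}{n^j\,j!\,a!\,b!}=\sum_{j\ge0}\frac{\tr(\tau^{\otimes j}D_j^2)}{j!\,n^j}.
\end{equation*}
All sums converge absolutely, by admissibility. The term $j=0$ is $F(\tau)^2$.
\end{IEEEproof}

Our building blocks are the functions $\mathcal E_{z,w}(\tau)=\tr\exp(z\tau_{11}+w\tau_{22})$, where $\tau_{11}$ and $\tau_{22}$ are the diagonal $d\times d$ blocks of $\tau$. The following bound for them does not depend on the dimension.

\begin{lemma} \label{lem:exp}
Let $z,w\in\CC$ and $r=\max\{|z|,|w|\}$. Then $\mathcal E_{z,w}$ is admissible, and its $k$-th coefficient has norm at most $r^k$ for $k\ge1$. Suppose further that $\tau=A\oplus B$ for a $K$-flat pair, that $z$ and $w$ have nonpositive real parts, and that $r\le2K\sqrt n$. Then
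\begin{equation*}
\sd(\mathcal E_{z,w})\le e^{CK}\frac r{\sqrt n}\qquad\text{and}\qquad\sd_2(\mathcal E_{z,w})\le e^{CK}\frac{r^2}n .
\end{equation*}
\end{lemma}
\begin{IEEEproof}
We first compute the derivatives, and then bound them.

\emph{Part (a) --} Let $M=zA+wB$. We have $\frac{\mathrm d}{\mathrm dt}\tr e^{M+tY}=\tr(Ye^{M+tY})$. Applying Duhamel's formula $j-1$ times gives
\begin{equation*}
\frac{\mathrm d^j}{\mathrm dt^j}\tr e^{M+tY}\Big|_{t=0}=\E\,\tr\big(e^{s_1M}Y\cdots e^{s_jM}Y\big),
\end{equation*}
where $s$ is uniform on the simplex $\{s_i\ge0,\ \sum_is_i=1\}$. For a permutation $\pi$, let $V_\pi$ be the operator that permutes the factors of $(\CC^d)^{\otimes j}$. Recall that $\tr(V_\pi\bigotimes_iX_i)$ is a product over the cycles of $\pi$, where each cycle contributes the trace of the product of the $X_i$ along it. Let $\gamma$ be a uniformly random $j$-cycle, independent of $s$. Taking $Y=zH_{11}+wH_{22}$, we obtain
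\begin{equation*}
D_j=\diag(z,w)^{\otimes j}\otimes\E\Big[V_\gamma\bigotimes_{i=1}^je^{s_iM}\Big].
\end{equation*}
This operator is permutation-invariant because $s$ is exchangeable. At $\tau=0$ its norm is at most $r^j$, which proves the first assertion.

\emph{Part (b) --} Let $W=|z|^2A+|w|^2B$, and let $(\gamma',s')$ be an independent copy of $(\gamma,s)$. Tracing out the factors $\CC^2$ gives
\begin{equation*}
\tr(\tau^{\otimes j}D_j^*D_j)=\E\,\tr\Big(V_{\gamma'}^{-1}V_\gamma\bigotimes_{i=1}^jX_i\Big),\qquad X_i=e^{s_iM}We^{s_i'M^*}.
\end{equation*}
Since $M+M^*$ is negative semidefinite, the exponentials are contractions. Hence $\|X_i\|_1\le2r^2$ and $\|X_i\|\le2r^2/K$, and a cycle of length $\ell$ contributes at most $(2r^2)^\ell K^{1-\ell}$ in absolute value. The permutation $\gamma'^{-1}\gamma$ takes each value with probability at most $1/(j-1)!$. Moreover, if $\#\pi$ is the number of cycles of $\pi$, then
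\begin{equation*}
\sum_\pi K^{\#\pi}=j!\binom{K+j-1}j\le j!\,2^{K+j-1}.
\end{equation*}
With $v=4r^2/(Kn)\le16K$, the $j$-th term of (\ref{eq:sd}) is therefore at most $2^{K-1}v^j/(j-1)!$. The sum over $j\ge1$ is at most $2^Kve^v$, and the sum over $j\ge2$ is at most $2^Kv^2e^v$.
\end{IEEEproof}

Below we form integrals of the functions $\mathcal E_{z,w}-d$. In each case the coefficient bound $r^k$ shows that the result is admissible and can be differentiated under the integral sign. We may then apply Minkowski's inequality to $\sd$ and $\sd_2$.

\subsection{Good-Turing Analogy}

For $m>0$ and nonnegative integers $(k,l)\ne(0,0)$, define the Poisson mixture
\begin{equation} \label{eq:phi}
\varphi_{k,l}=\int\frac{(ma)^k}{k!}\frac{(mb)^l}{l!}\,e^{-m(a+b)}\ud\mu(a,b).
\end{equation}
Note that $\sum\varphi_{k,l}=\int(1-e^{-m(a+b)})\ud\mu\le m$.

To interpret (\ref{eq:phi}), draw $\mathrm{Poisson}(m)$ samples from each of two classical distributions $p$ and $q$. The expected number of symbols seen $k$ times in the first sample and $l$ times in the second is (\ref{eq:phi}), with $\mu$ replaced by the counting measure of the points $(p_i,q_i)$. Furthermore, the Good-Turing reweighting $\big((k+1)\varphi_{k+1,l}+(l+1)\varphi_{k,l+1}\big)/m$ is exactly the Poisson mixture of the shadow $P$. In the quantum problem there are no symbols to count. Nevertheless, the next theorem provides observables $\hat\varphi_{k,l}$ that behave like such counts. Following OTD, we call them a \emph{pseudo-empirical measure}.

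\begin{theorem} \label{thm:pseudo}
Let $m=K\sqrt n$, and let $\{c_{k,l}\}$ be real and absolutely summable. Then $\sum c_{k,l}\varphi_{k,l}$ extends to an admissible function that is real on Hermitian matrices. At every $K$-flat pair,
\begin{equation*}
\sd\Big(\sum c_{k,l}\varphi_{k,l}\Big)\le e^{CK}\sum|c_{k,l}| .
\end{equation*}
\end{theorem}
\begin{IEEEproof}
For $\alpha,\beta\in[0,2\pi]$, let $z=m(e^{i\alpha}-1)$ and $w=m(e^{i\beta}-1)$. These have nonpositive real parts and modulus at most $2K\sqrt n$. The left side of (\ref{eq:laplace}) equals $\sum\varphi_{k,l}(e^{ik\alpha+il\beta}-1)$. Extracting a Fourier coefficient gives
\begin{equation*}
\varphi_{k,l}=\frac1{4\pi^2}\int_0^{2\pi}\!\!\int_0^{2\pi}\!\!\int_0^1e^{-ik\alpha-il\beta}\,\frac{1-t}t\,\big(\mathcal E_{tz,tw}-d\big)\ud t\ud\alpha\ud\beta .
\end{equation*}
The right side is admissible. Its constant term vanishes, and its $j$-th coefficient has norm at most $(2m)^j$, for all $k$ and $l$. It is real on Hermitian matrices, because there $\overline{\mathcal E_{z,w}}=\mathcal E_{\bar z,\bar w}$. By Lemma \ref{lem:exp}, $\sd(\mathcal E_{tz,tw})\le te^{CK}$, so $\sd(\varphi_{k,l})\le e^{CK}$. Summing against $c_{k,l}$ completes the proof.
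\end{IEEEproof}

Thus $n$ copies stand in for $K\sqrt n$ classical samples, at the cost of noise $e^{CK}$. The rare-events regime, where the sample size is comparable to the alphabet size, corresponds to $n$ near $d^2$. OTD go on to fit a mixing distribution and integrate against it. Our observables need not commute, so we form the required linear combination first and measure only once. Estimators that are linear in the counts go back, in the classical setting, to work such as \cite{VV}.

\section{Constructing \texorpdfstring{$\Psi$}{Psi} via Band-Limited Approximation} \label{sec:surrogates}

Both of our surrogates start from one smooth approximation of $|x|$. Let $\xi$ have density $q(x)$ proportional to $(\sin(x/16)/x)^4$. Then $\E|\xi|<\infty$, and the characteristic function $\hat q$ is real, even, and supported on $[-\frac14,\frac14]$. Define
\begin{equation} \label{eq:psi}
\psi(x)=\E\big(|x|-|\xi|\big)_+=|x|-\E\min\{|x|,|\xi|\}.
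\end{equation}

\begin{lemma} \label{lem:psi}
The function $\psi$ extends to the even entire function
\begin{equation} \label{eq:psi-fourier}
\psi(x)=\frac1\pi\int_{-1/4}^{1/4}\frac{1-\cos tx}{t^2}\,\hat q(t)\ud t ,
\end{equation}
which satisfies $|\psi(x)|\le Ce^{|x|/3}$ on $\CC$. On $\RR$ we have $|\psi'|\le1$ and, for a universal constant $C_0$,
\begin{equation} \label{eq:psi-sandwich}
\frac{x^2}{|x|+C_0}\le\psi(x)\le|x| .
\end{equation}
\end{lemma}
\begin{IEEEproof}
Both sides of (\ref{eq:psi-fourier}) have second derivative $2q$, and both have value and slope zero at the origin. The growth bound follows from $|1-\cos z|\le|z|^2e^{|z|}$. The bounds $|\psi'|\le1$ and $\psi(x)\le|x|$ are clear from (\ref{eq:psi}). For $|x|\ge2\E|\xi|$ we have $\psi(x)\ge|x|-\E|\xi|\ge x^2/(|x|+2\E|\xi|)$. On the remaining compact interval, $\psi(x)/x^2$ is continuous and positive, with value $q(0)$ at the origin, so it is bounded below.
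\end{IEEEproof}

\subsection{Spectral Surrogate}

The first construction uses only the eigenvalues of $A-B$.

\begin{definition}
Let $S_m(A,B)=\tr\psi\big(m(A-B)\big)$. The \emph{spectral surrogate} is $\Psi^{\mathrm{sp}}_m=S_m/(2m)$.
\end{definition}

\begin{theorem} \label{thm:spectral}
The function $\Psi^{\mathrm{sp}}_m$ is an admissible surrogate of resolution $C_0d/m$. If $0<m\le K\sqrt n$, then $\sd(\Psi^{\mathrm{sp}}_m)\le e^{CK}/\sqrt n$ at every $K$-flat pair.
\end{theorem}
\begin{IEEEproof}
Let $\lambda_i$ be the eigenvalues of $A-B$, so that $\sum_i|\lambda_i|=2T$. By (\ref{eq:psi-sandwich}) and the Cauchy--Schwarz inequality,
\begin{equation*}
T\ge\Psi^{\mathrm{sp}}_m\ge\frac12\sum_{i=1}^d\frac{\lambda_i^2}{|\lambda_i|+C_0/m}\ge\frac{2T^2}{2T+C_0d/m}\ge\frac{T^2}{T+C_0d/m}.
\end{equation*}
Next, (\ref{eq:psi-fourier}) gives
\begin{equation*}
S_m=\frac1{2\pi}\int_{-1/4}^{1/4}\big(2d-\mathcal E_{itm,-itm}-\mathcal E_{-itm,itm}\big)\frac{\hat q(t)}{t^2}\ud t .
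\end{equation*}
The coefficients of order $0$ and $1$ cancel in the integrand, so $S_m$ is admissible. Lemma \ref{lem:exp} gives $\sd_2(S_m)\le e^{CK}m^2/n$. The first derivative is $D_1S_m=m\diag(1,-1)\otimes\psi'(m(A-B))$, whose norm is at most $m$, so the term $j=1$ of (\ref{eq:sd}) is at most $2m^2/n$. Since $m\le K\sqrt n$, we conclude that $\sd(S_m)\le e^{CK}m/\sqrt n$.
\end{IEEEproof}

\subsection{Poisson Mixture Surrogate}

The second construction gains resolution near the origin of the quadrant that carries the shadow. It uses the factorization $|x-y|=|\sqrt x-\sqrt y|\,(\sqrt x+\sqrt y)$, as Jiao, Han and Weissman \cite{JHW} do for the classical $L_1$ distance.

\begin{definition}
For $x,y,s\ge0$, let
\begin{gather*}
p(x,y)=\frac1K\,\psi\big(\sqrt{Kx}-\sqrt{Ky}\big)\,\psi\big(\sqrt{Kx}+\sqrt{Ky}\big),\qquad
\chi(s)=e^{-s}\sum_{j=0}^K\frac{s^j}{j!},\\
g(x,y)=\chi(x+y)\,p(x,y)+\big(1-\chi(x+y)\big)\,\psi(x-y).
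\end{gather*}
With $m=K\sqrt n$, the \emph{Poisson mixture surrogate} is $\Psi^{\mathrm{mix}}=\frac1m\int g(ma,mb)\ud\mu(a,b)$.
\end{definition}

\begin{theorem} \label{thm:mixture}
The function $\Psi^{\mathrm{mix}}$ is an admissible surrogate of resolution $C\big(\frac d{Km}+\sqrt{\frac d{Km}}\,\big)$. At every $K$-flat pair, $\sd(\Psi^{\mathrm{mix}})\le e^{CK}/\sqrt n$.
\end{theorem}
\begin{IEEEproof}
There are three steps: \emph{(a)} a pointwise bound on $g$, \emph{(b)} its integration against $\mu$, and \emph{(c)} an expansion in the Poisson mixture (\ref{eq:phi}).

\emph{Part (a) --} Let $r=|x-y|$. Apply (\ref{eq:psi-sandwich}) to both factors of $p$, and use $|\sqrt x-\sqrt y|+\sqrt x+\sqrt y\le2\sqrt{x+y}$. This gives
\begin{equation*}
\frac{r^2}{r+2C_0\sqrt{(x+y)/K}+C_0^2/K}\le p(x,y)\le r .
\end{equation*}
Since $1-\chi(s)$ is a Poisson tail probability, Markov's inequality gives $0\le1-\chi(s)\le\min\{1,s/K\}\le\sqrt{s/K}$. The map $s\mapsto r^2/(r+s)$ is convex and decreasing, and therefore
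\begin{equation*}
\frac{r^2}{r+3C_0\sqrt{(x+y)/K}+C_0^2/K}\le g(x,y)\le r .
\end{equation*}
Write $\zeta=9C_0^2/(Km)$, $\Delta=|a-b|$ and $\tilde g=g(ma,mb)/m$. After rescaling, we have
\begin{equation} \label{eq:pointwise}
\frac{\Delta^2}{\Delta+\sqrt{\zeta(a+b)}+\zeta}\le\tilde g\le\Delta .
\end{equation}

\emph{Part (b) --} The upper bound $\Psi^{\mathrm{mix}}\le T$ follows from (\ref{eq:integrals}). For the lower bound, let $\delta=25d\zeta+5\sqrt{d\zeta}$, which satisfies $\delta^2\ge25d\zeta(1+\delta)$. Let $\kappa=T/(T+\delta)$. We claim that
\begin{equation*}
\tilde g\ge(2\kappa-\kappa^2)\Delta-\kappa^2\sqrt{\zeta(a+b)}-\min\{\kappa^2\zeta,\ 2\kappa\Delta\}.
\end{equation*}
If the minimum is $\kappa^2\zeta$, this follows from (\ref{eq:pointwise}) and the inequality $\Delta^2/s\ge2\kappa\Delta-\kappa^2s$ for $s>0$. If it is $2\kappa\Delta$, this follows from $\tilde g\ge0$. Now bound the minimum by the geometric mean $\sqrt{2\kappa^3\zeta\Delta}$, and integrate using (\ref{eq:integrals}). Since $T=\kappa(T+\delta)\le\kappa(1+\delta)$, we obtain
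\begin{align*}
\Psi^{\mathrm{mix}}&\ge(2\kappa-\kappa^2)T-2\kappa^2\sqrt{d\zeta}-\tfrac83\sqrt{\kappa^3d\zeta T}\\
&\ge(2\kappa-\kappa^2)T-5\kappa^2\sqrt{d\zeta(1+\delta)}
\ \ge\ 2\kappa T-\kappa^2(T+\delta)\ =\ \frac{T^2}{T+\delta}.
\end{align*}

\emph{Part (c) --} We can write $g(x,y)=\psi(x-y)+e^{-x-y}G(x,y)$, where
\begin{equation*}
G(x,y)=\big(p(x,y)-\psi(x-y)\big)\sum_{j=0}^K\frac{(x+y)^j}{j!}.
\end{equation*}
The entire function $\psi(\alpha-\beta)\psi(\alpha+\beta)$ is even in $\alpha$ and in $\beta$ separately. Hence $p$ and $G$ extend to entire functions of $(x,y)$. For complex $x$ and $y$, with $s=|x|+|y|$, Lemma \ref{lem:psi} gives
\begin{equation*}
|\psi(x-y)|\le Ce^{s/3},\qquad|p(x,y)|\le Ce^{\frac23\sqrt{2Ks}}\le Ce^{(2K+s)/3}.
\end{equation*}
The truncated exponential series is at most $6^Ke^{s/6}$ in modulus. Thus $|G(x,y)|\le e^{CK}e^{s/2}$. Let $c_{k,l}=\partial_x^k\partial_y^lG(0,0)$. These numbers are real, and $c_{0,0}=0$. Cauchy's estimate with radii $2k$ and $2l$, together with Stirling's formula, gives $|c_{k,l}|\le e^{CK}(k+1)(l+1)2^{-k-l}$. In particular $\sum|c_{k,l}|\le e^{CK}$. By (\ref{eq:hein}) and dominated convergence,
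\begin{equation*}
\Psi^{\mathrm{mix}}=\int_0^12(1-t)\,\Psi^{\mathrm{sp}}_{tm}\ud t+\frac1m\sum_{(k,l)\ne(0,0)}c_{k,l}\,\varphi_{k,l}.
\end{equation*}
Admissibility and the bound on $\sd$ now follow from Theorems \ref{thm:pseudo} and \ref{thm:spectral}.
\end{IEEEproof}

Both surrogates, as extended in these proofs, are real on Hermitian matrices, so Lemma \ref{lem:variance} applies to them.

\subsection{Removing the Flatness Assumption}

Projecting by $Q$ may destroy much of the trace distance. We recover the lost part with a coarse spectral surrogate, which needs no flatness.

\begin{theorem} \label{thm:statistic}
There is a universal constant $C_*\ge1$ with the following property. For every $K$ and every $n\ge dK^2$, there is a measurement on $O(n)$ copies of two unknown states whose outcome $Y$ satisfies, with probability at least $0.9$,
\begin{equation*}
\frac{T^2}{T+\delta}-\frac{e^{C_*K}}{\sqrt n}\le Y\le T+\frac{e^{C_*K}}{\sqrt n},
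\qquad\text{where}\quad
\delta=C_*\min\bigg\{\frac d{K\sqrt n},\ \frac d{K^2\sqrt n}+\sqrt{\frac d{K^2\sqrt n}}\bigg\}
\end{equation*}
and $T=T(\rho,\sigma)$.
\end{theorem}
\begin{IEEEproof}
Apply Lemma \ref{lem:flat}, and condition on a successful outcome $Q$. Let $T'=T(A,B)\le T$. Let $\Psi$ be whichever of $\Psi^{\mathrm{sp}}_{K\sqrt n}$ and $\Psi^{\mathrm{mix}}$ has the smaller resolution, and let $\Psi_0=\Psi^{\mathrm{sp}}_{\sqrt n}$. On three independent Poisson states of intensity $n$, measure the estimators of the three terms of
\begin{equation*}
y=\Psi(A,B)+\Psi_0(\rho,\sigma)-\Psi_0(A,B),
\end{equation*}
and combine the outcomes into $Y$. By Lemma \ref{lem:variance} and Theorems \ref{thm:spectral} and \ref{thm:mixture}, $Y$ has mean $y$ and standard deviation at most $e^{CK}/\sqrt n$. For the two terms with $\Psi_0$, we use here only that every pair is $1$-flat.

By (\ref{eq:psi}), $T-\Psi_0(\rho,\sigma)=\tr f(\rho-\sigma)$ and $T'-\Psi_0(A,B)=\tr f(A-B)$, where $f(x)=\frac12\E\min\{|x|,|\xi|/\sqrt n\}$. The total variation of $f$ is $\E|\xi|/\sqrt n$. By Lemma \ref{lem:flat}(ii), $y$ is therefore within $CK/\sqrt n$ of $\Psi(A,B)+T-T'$. Since $x-x^2/(x+\delta)$ is increasing on $x\ge0$,
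\begin{equation*}
T\ge\Psi(A,B)+T-T'\ge\frac{T'^2}{T'+\delta}+T-T'\ge\frac{T^2}{T+\delta}.
\end{equation*}
By Chebyshev's inequality, $Y$ is within ten standard deviations of $y$ with probability at least $0.99$. Finally, we abort if the three Poisson states call for more than $600n$ copies, which has probability at most $0.01$.
\end{IEEEproof}

\section{Constructing Hard Instances via Moment Matching} \label{sec:lower}

For the lower bound we use randomly rotated states, whose eigenvalues are drawn from one of two mixing distributions with matching moments. This technique is well established classically \cite{WY,CJKL}. Quantum versions were given by Fanizza, O'Donnell and Wadhwa \cite{FOW} and by Wang \cite{Wang}. Wang's general theorem asks for order $\log d$ matching moments. We need a bound that works with only order $L$ of them, where $L$ may be constant.

\subsection{Indistinguishable Mixtures}

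Fix $n>0$, and let
\begin{equation*}
d'=\lfloor d/2\rfloor,\qquad h=\frac1{\sqrt{8n}},\qquad J=\big[-\min\{1/d,h\},\ h\big].
\end{equation*}
Given a probability measure $\nu$ on $J$, draw $x_1,\dots,x_{d'}$ independently from $\nu$ and a unitary $U$ from the Haar measure. Put
\begin{equation} \label{eq:prior}
\tau=U\big(I/d+\diag(x_1,\dots,x_{d'},0,\dots,0)\big)U^*,\qquad\Omega_\nu=\E\,\Poi(n\tau).
\end{equation}
The matrix $\tau$ is positive semidefinite, and $\tr\tau\ge1/2$.

\begin{lemma} \label{lem:indist}
If two probability measures $\nu_0$ and $\nu_1$ on $J$ have the same first $K\ge2$ moments, then
\begin{equation*}
\|\Omega_{\nu_1}-\Omega_{\nu_0}\|_1\le2d\sqrt n\,2^{-K}\int|x|\ud\nu_0 .
\end{equation*}
\end{lemma}
\begin{IEEEproof}
We treat a single eigenvalue by a second moment calculation in the style of \cite{OWad}, and then reduce to that case.

\emph{Part (a) --} Let $D=d-d'+1\ge d/2$. For $x\in J$ and a unit vector $v\in\CC^D$, let $\Phi_{x,v}=\Poi\big(n(I_D/d+xvv^*)\big)$. Let $\Phi=\Poi(nI_D/d)$, which is a positive scalar on each summand. Summing over the number of copies gives
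\begin{align*}
\tr\big(\Phi^{-1}\Phi_{x,v}\Phi_{x',v'}\big)
&=e^{-n(D/d+x+x')}\exp\Big(nd\,\tr\big[(I_D/d+xvv^*)(I_D/d+x'v'v'^*)\big]\Big)\\
&=\exp\big(nd\,xx'\,|\langle v,v'\rangle|^2\big).
\end{align*}
Let $v$ and $v'$ be independent and uniform on the unit sphere. Then $\E|\langle v,v'\rangle|^{2k}=\binom{D+k-1}k^{-1}\le k!/D^k$. Put $\Xi=\int\E\,\Phi_{x,v}\ud(\nu_1-\nu_0)(x)$ and $b_k=\int x^k\ud(\nu_1-\nu_0)$. By the Cauchy--Schwarz inequality,
\begin{equation*}
\|\Xi\|_1^2\le\tr(\Phi^{-1}\Xi^2)\le\sum_{k>K}(2n)^kb_k^2 .
\end{equation*}
The second moments of $\nu_0$ and $\nu_1$ agree, so for $k>K$ we have $|b_k|\le2h^{k-2}\int x^2\ud\nu_0\le2h^{k-1}\int|x|\ud\nu_0$. As $2nh^2=1/4$, summing the geometric series gives
\begin{equation} \label{eq:onespike}
\|\Xi\|_1\le4\sqrt n\,2^{-K}\int|x|\ud\nu_0 .
\end{equation}

\emph{Part (b) --} Change the laws of $x_1,\dots,x_{d'}$ from $\nu_0$ to $\nu_1$ one at a time. At step $i$, condition on all $x_j$ with $j\ne i$. Let $\mathcal V\cong\CC^D$ be spanned by coordinate $i$ and the last $d-d'$ coordinates. The Haar measure is invariant under right multiplication by a unitary that acts only on $\mathcal V$. Therefore $\tau$ has the same law as
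\begin{equation*}
U\big((I_D/d+x_ivv^*)\oplus\tau'\big)U^*,
\end{equation*}
where $v$ is uniform on the unit sphere of $\mathcal V$ and independent of $U$, and $\tau'$ is a fixed matrix on $\mathcal V^\perp$. The corresponding averaged Poisson state is obtained from $\E\,\Phi_{x_i,v}$ by superposing $\Poi(n\tau')$ and then rotating all copies by the same random $U$. This is a channel that does not depend on $x_i$. Channels contract the trace norm of Hermitian operators, so each step changes the state by at most (\ref{eq:onespike}). There are at most $d/2$ steps.
\end{IEEEproof}

\subsection{Mixing Distributions}

We now want $\nu_1$ to move most eigenvalues by at least some amount $s$, while $\nu_0$ has a much smaller first absolute moment. As in \cite{CJKL}, we obtain such measures by duality. Let
\begin{equation*}
\Gamma=2\min\Big\{\frac{K^2}h,\ \max\Big\{\frac Kh,\ K\sqrt{\frac dh}\Big\}\Big\}.
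\end{equation*}

\begin{lemma} \label{lem:priors}
Suppose that $0<s\le1/(2d)$ and $s\Gamma\le1/2$. Then there are probability measures $\nu_0$ and $\nu_1$ on $J$, with the same first $K$ moments, such that
\begin{equation*}
\int|x|\ud\nu_0\le s^2\Gamma\qquad\text{and}\qquad\nu_1\{|x|\ge s\}\ge\tfrac12 .
\end{equation*}
\end{lemma}
\begin{IEEEproof}
Since $\Gamma\ge2/h$, we have $s\le\frac12\min\{1/d,h\}$. Write $J=[\alpha,\beta]$, and let $p$ be a real polynomial of degree at most $K$. The inequalities of Markov and Bernstein state that, for $x$ in the interior of $J$,
\begin{equation*}
|p'(x)|\le\min\Big\{\frac{2K^2}{\beta-\alpha},\ \frac K{\sqrt{(x-\alpha)(\beta-x)}}\Big\}\max_J|p| .
\end{equation*}
Hence $|p'|\le\Gamma\max_J|p|$ on $[-s,s]$. Let $J'=J\setminus(-s,s)$. Every point of $(-s,s)$ is within $s$ of $s$ or of $-s$, so $\max_J|p|\le\max_{J'}|p|+\frac12\max_J|p|$. It follows that
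\begin{equation*}
\Big|\frac s2\big(p(s)-p(-s)\big)\Big|\le s^2\Gamma\max_J|p|\le2s^2\Gamma\max_{J'}|p| .
\end{equation*}
By the Hahn--Banach and Riesz theorems, this linear functional of $p$ is represented by a signed measure on $J'$ of total variation at most $2s^2\Gamma$. Divide that measure by $x$, and call the result $\omega$. Then $\int|x|\ud|\omega|\le2s^2\Gamma$, $|\omega|(J')\le2s\Gamma\le1$, and
\begin{equation*}
\int x^k\ud\omega=\tfrac12\big(s^k+(-s)^k\big),\qquad k=1,\dots,K .
\end{equation*}
Let $\omega=\omega_+-\omega_-$ be the Jordan decomposition. Take $\nu_0$ to be $\frac12\omega_+$, and take $\nu_1$ to be $\frac12\omega_-$ plus atoms of mass $\frac14$ at $s$ and at $-s$. Complete each to a probability measure with an atom at $0$.
\end{IEEEproof}

\begin{theorem} \label{thm:lower}
Let $d\ge48$ and $0<\theta\le\eps\le1/200$. Any test that distinguishes $T(\rho,I/d)\le\theta$ from $T(\rho,I/d)\ge2\eps$ with probability at least $2/3$ uses at least $c\,R(d,\theta,\eps)^2$ copies.
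\end{theorem}
\begin{IEEEproof}
Suppose that a test uses $N\ge1$ copies, and let $n=100N$. We derive a contradiction from $\sqrt n\le\gamma R$, where $\gamma\le1$ is a small universal constant. Let $K=\lceil2L\rceil\in[2,3L]$ and $s=100\eps/d\le1/(2d)$.

We have $1/h\le3\gamma R$. If $u\le1$, then $K^2/h\le54\gamma du$. If $u\ge1$, then $K/h\le9\gamma du$ and $K\sqrt{d/h}\le3\sqrt{6\gamma}\,du$. In both cases $\Gamma\le108\sqrt\gamma\,du$. Since $\eps u\le1$ and $\eps^2u=\theta$, we can fix $\gamma$ so that
\begin{equation*}
s\Gamma\le\tfrac12\qquad\text{and}\qquad ds^2\Gamma\le\theta/20 .
\end{equation*}
Take $\nu_0$ and $\nu_1$ from Lemma \ref{lem:priors}. We have $\sqrt n\,\theta\le du\theta\le e^L\le2^K$, so Lemma \ref{lem:indist} gives
\begin{equation} \label{eq:close}
\|\Omega_{\nu_1}-\Omega_{\nu_0}\|_1\le1/10 .
\end{equation}

Now let $\rho=\tau/\tr\tau$, with $\tau$ as in (\ref{eq:prior}). Put $Z=\sum_i|x_i|$ and $\bar x=\sum_ix_i/d$. Then
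\begin{equation*}
2\,T(\rho,I/d)\,\tr\tau=\sum_{i\le d'}|x_i-\bar x|+(d-d')|\bar x| .
\end{equation*}
The right side lies between $Z$ and $2Z$, because $d-d'\ge d'$ and $d|\bar x|\le Z$. Also $\frac12\le\tr\tau\le1+Z$. Therefore
\begin{equation*}
\frac Z{2(1+Z)}\le T(\rho,I/d)\le2Z .
\end{equation*}
Under $\nu_0$ we have $\E[2Z]\le ds^2\Gamma\le\theta/20$, so $T\le\theta$ with probability at least $0.95$. Under $\nu_1$, Hoeffding's inequality shows that at least $d'/4\ge d/12$ of the $|x_i|$ are at least $s$, with probability at least $1-e^{-d'/8}\ge0.95$. On that event $Z\ge8\eps$, and so $T\ge2\eps$.

The state $\Poi(n\tau)$ contains a Poisson number of copies of $\rho$, with mean at least $50N$. By Chebyshev's inequality, there are at least $N$ of them with probability at least $0.97$. Run the test on the first $N$ copies, and reject if there are too few. This accepts $\Omega_{\nu_0}$ with probability at least $\frac23-0.08$, and $\Omega_{\nu_1}$ with probability at most $\frac13+0.08$, which contradicts (\ref{eq:close}).
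\end{IEEEproof}

\section{Applications} \label{sec:applications}

\subsection{Testing Closeness and Mixedness}

We can now prove the main result. It is enough to give the upper bound for closeness testing and the lower bound for mixedness testing. Since $L\ge1$, (\ref{eq:R}) implies that
\begin{equation} \label{eq:Rbounds}
du/L^2\le R\le du .
\end{equation}

\begin{IEEEproof}[Proof of Theorem \ref{thm:main}]
\emph{Upper bound --} Let $\theta=\max\{\min\{\eta,\eps\},\eps/\sqrt d\}$, and define $u$, $L$ and $R$ with this $\theta$. If $\theta=\eps/\sqrt d$, then $R^2\le d/\eps^2$ by (\ref{eq:Rbounds}). So $R^2\le N^*$ in all cases.

Apply Theorem \ref{thm:statistic} with $K=\lceil L/(2C_*)\rceil$ and $\sqrt n=\Lambda R$, where $\Lambda$ is a large universal constant. We have $du\theta=d\theta^2/\eps^2\ge1$, so $du\theta\ge e^L/4$. With (\ref{eq:Rbounds}) and $u\ge\theta$, this gives
\begin{equation*}
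\sqrt n\,\theta\ge\frac{\Lambda e^L}{4L^2}\qquad\text{and}\qquad n\ge\frac{\Lambda^2d\,e^L}{4L^4}.
\end{equation*}
On the other hand, $e^{C_*K}\le e^{C_*}e^{L/2}$ and $K\le2L$. For $\Lambda$ large enough, we therefore have $e^{C_*K}/\sqrt n\le\theta/5$ and $n\ge dK^2$.

It remains to check the resolution. If $R=du/L$, then $d/(K\sqrt n)\le2C_*/(\Lambda u)$. Otherwise $R=d(u+u^2)/L^2$, and $d/(K^2\sqrt n)\le(4C_*^2/\Lambda)\min\{u^{-1},u^{-2}\}$. In either case, for $\Lambda$ large enough, $\delta\le1/(4u)=\eps^2/(4\theta)$. By Lemma \ref{lem:threshold}, accepting when $Y\le\eta+\theta/4$ is an $(\eta,\eps)$-test with $O(N^*)$ copies.

\emph{Lower bound --} Suppose first that $\eta\le\eps$. Then an $(\eta,\eps)$-test distinguishes $T\le\eta$ from $T\ge2\eps$. Distinguishing $\rho=I/d$ from $T(\rho,I/d)\ge2\eps$ already takes $cd/\eps^2$ copies \cite{OW15}. The second term of (\ref{eq:main}) vanishes if $\eta=0$, and is otherwise supplied by Theorem \ref{thm:lower}.

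Suppose next that $\eta>\eps$ and $d\ge96$. Let $d_1=\lfloor d/2\rfloor$, $d_2=d-d_1$ and $w=d_1/d\in[\frac13,\frac12]$. Since $(1-w)(1-1/d_2)>1/3$, there is a state $\omega$ on $\CC^{d_2}$ with $(1-w)\,T(\omega,I/d_2)=\eta-\eps$. One copy of a state $\rho$ on $\CC^{d_1}$ yields one copy of $w\rho\oplus(1-w)\omega$, and
\begin{equation*}
T\big(w\rho\oplus(1-w)\omega,\ I/d\big)=w\,T(\rho,I/d_1)+\eta-\eps .
\end{equation*}
An $(\eta,\eps)$-test thus distinguishes $T(\rho,I/d_1)\le\eps/w$ from $T(\rho,I/d_1)\ge2\eps/w$. By Theorem \ref{thm:lower}, it uses at least $cR(d_1,\eps/w,\eps/w)^2$ copies, which is of the order of $R(d,\eps,\eps)^2$. By (\ref{eq:Rbounds}), this is also at least $cd/\eps^2$.

Finally, if $\eta>\eps$ and $d<96$, then $N^*=O(\eps^{-2})$. Consider the two diagonal states of the form $(1-t)I/d+te_1e_1^*$ at distances $\eta$ and $\eta+\eps$ from $I/d$. Both have $t<0.7$, so their eigenvalues are bounded below by a constant, and their relative entropy is $O(\eps^2)$. By Pinsker's inequality, distinguishing them takes $c/\eps^2$ copies.
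\end{IEEEproof}

\begin{remarks*} Theorem \ref{thm:main} has the following consequences.
\begin{itemize}
\item[(i)] For $\eta\le\eps$, the copy complexity is $d/\eps^2+d^2\eta^2/\eps^4$ up to logarithmic factors. For fixed $\eps$, it is $\Theta\big(d+d^2\eta^2/\log^4(e+d\eta^2)\big)$.
\item[(ii)] For $\eta\le\eps$, let $X=d\eta^2/\eps^2$. By (\ref{eq:Rbounds}), the ratio of $N^*$ to $d/\eps^2$ lies between $1+X/\log^4(e+X)$ and $1+X$. Tolerance therefore costs only a constant factor if and only if $\eta=O(\eps/\sqrt d)$. So the test of \cite{BOW} is as tolerant as its number of copies allows. The analogous statement for classical $\ell_2$ tests is false \cite{CJKL}.
\item[(iii)] In the classical identity testing bound of \cite{CJKL}, the term due to tolerance is $d(u+u^2)/\log d$. Replacing $\log d$ by $L$, and equating the result with the effective sample size $L\sqrt n$ of Section \ref{sec:pseudo}, reproduces the second branch of (\ref{eq:R}). The first branch takes over when $u\ge L-1$.
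\end{itemize}
\end{remarks*}

\subsection{Testing States of Low Rank}

The dimension can be replaced by the rank. Lowe and Tan \cite{LT} give a general reduction of this kind. We include a short argument for the case that we need.

\begin{corollary*}
Let $2\le r\le d$, and let $\eta$ and $\eps$ be as in Theorem \ref{thm:main}. If both states are promised to have rank at most $r$, the copy complexity of closeness testing is $\Theta(N^*(r,\eta,\eps))$.
\end{corollary*}
\begin{IEEEproof}
The lower bound follows by embedding $\CC^r$ in $\CC^d$. For the upper bound, we may enlarge the space so that $d\ge2r$. Take the test of Theorem \ref{thm:main} in dimension $2r$. It uses $N=O(N^*(2r,\eta,\eps))=O(N^*(r,\eta,\eps))$ copies. Average its accepting operator over conjugation by $U^{\otimes2N}$, and call the result $M$. This is still a valid test, since $T$ is unitarily invariant.

By Schur--Weyl duality, $M$ is the image of an element $a$ of the group algebra of the symmetric group on $2N$ letters. This algebra is a direct sum of matrix algebras. Choose $a$ to vanish on the summands that act as zero on $(\CC^{2r})^{\otimes2N}$. Then $0\le a\le1$, so $a$ defines an accepting operator on $(\CC^d)^{\otimes2N}$. If $\mathcal V$ is a subspace of dimension $2r$ that contains the supports of both states, then $a$ acts on $\mathcal V^{\otimes2N}$ as $M$. The acceptance probabilities are therefore the same as in dimension $2r$.
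\end{IEEEproof}

\subsection{Algorithmic Considerations}

The test is explicit. It performs a coarse tomography, measures three observables, and compares a sum with a threshold. Each observable is a linear combination of cyclic permutations of subsets of the copies, with coefficients determined by $\psi$ and by which state each copy comes from. These measurements are collective, and we make no claim about their gate complexity. Our lower bound applies to all measurements, but we do not determine the price of tolerance when copies must be measured one at a time. We have not tried to optimize the constants $1/3$ and $10^{-3}$ in Theorem \ref{thm:main}.

\end{document}
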